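\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\rk}{\operatorname{rk}}

\title{Finiteness of Milnor fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
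We prove that the link of any normal surface singularity has only finitely many Milnor fillings up to Stein deformation, when all analytic structures and all smoothings are taken into account. Baykur, N\'emethi and Plamenevskaya had bounded the Betti numbers of these fillings, and had proved finiteness up to diffeomorphism for sandwiched singularities. Our theorem also covers Milnor fibers of non-normal isolated singularities, and we show that P-resolutions produce only finitely many diffeomorphism types. For general Stein fillings, finiteness fails even in the rational case: we construct links of rational singularities with infinitely many homotopy types of Stein fillings.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)$ be a normal complex surface singularity, and let $Y$ be its oriented link. The complex tangent lines to $Y$ form a contact structure $\xi$, which is determined by $Y$ up to contactomorphism \cite{CNPP}. A one-parameter deformation of $(X,0)$ is a flat germ $\lambda\colon(\XX,0)\to(\CC,0)$ with central fiber $X$. Its \emph{nearby fiber} is the part of $X_t=\lambda^{-1}(t)$ in a small closed ball about the origin, where $t\neq0$ is much smaller than the radius. If the nearby fiber is smooth, then $\lambda$ is a smoothing and the nearby fiber is its \emph{Milnor fiber}, a Stein domain with contact boundary $(Y,\xi)$. The Stein fillings that arise in this way, from any singularity with link $Y$, are the \emph{Milnor fillings} of $(Y,\xi)$. (The minimal resolution is often added to the list; it contributes one more diffeomorphism type.)

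A single germ has finitely many Milnor fibers, because the base of its versal deformation has finitely many components. However, the link usually carries infinitely many analytic structures, and their deformation spaces can be very different. Baykur, N\'emethi and Plamenevskaya \cite[Theorem~1.1]{BNP} proved that the Euler characteristic, the signature and $b_2^\pm$ of the Milnor fillings are bounded in terms of $Y$. They proved finiteness up to diffeomorphism for sandwiched singularities \cite[Theorem~1.2]{BNP}, and left open whether some link has infinitely many Milnor fillings.

Popescu-Pampu \cite{PP} had raised the finiteness problem for a larger class. By an \emph{isolated surface singularity} we mean a reduced irreducible two-dimensional germ that is smooth away from the origin; its link is the link of its normalization. He showed that non-normal singularities can have Milnor fibers that their normalizations do not have. Our main result is finiteness in this generality.

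\begin{theorem}\label{thm:main}
Let $(Y,\xi)$ be the contact link of a normal surface singularity. The Milnor fibers of all smoothings of all isolated surface singularities with link $Y$, normal or not, fall into finitely many Stein deformation classes. In particular, $(Y,\xi)$ has finitely many Milnor fillings up to orientation-preserving diffeomorphism.
\end{theorem}

Two Stein domains are \emph{Stein deformation equivalent} if, after they are identified by a diffeomorphism, their Stein structures are joined by a smooth path of Stein domain structures. This is finer than topological equivalence even among Milnor fillings of one link: Mori \cite{Mori} found homeomorphic ones that are not symplectic deformation equivalent. The question in \cite{PP} is worded relative to the boundary. Since links of different analytic types have no preferred identification in general, we count fillings without fixing a parametrization of the boundary, as in \cite[Theorem~1.2]{BNP}.

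Algebraic geometry supplies further fillings. One can take a proper modification $X'\to X$ and smooth $X'$ instead of $X$. The main examples are $\QQ$-Gorenstein smoothings of P-resolutions \cite{Kol}. When $X$ is not rational, a deformation of $X'$ need not induce one of $X$, and it is asked in \cite[Section~1]{BNP} whether the fillings generated by P-resolutions have bounded topology. We prove more; the definitions are recalled in Subsection~\ref{ss:modifications}.

\begin{theorem}\label{thm:P}
Fix a link $Y$. Up to diffeomorphism, the fillings obtained by smoothing modifications of normal singularities with link $Y$ are blow-ups of finitely many $4$--manifolds. Those obtained from $\QQ$-Gorenstein smoothings of P-resolutions have finitely many diffeomorphism types.
\end{theorem}

The proof in \cite{BNP} for sandwiched singularities uses the de Jong--van Straten theory, which is specific to that class. We also reduce the problem to plane curves, but we do so through branched covers. Let $B\subset\CC^2$ be the closed unit ball. Let $D\subset\CC^2$ be a reduced algebraic curve of degree at most $d$, which is smooth at the points of $\partial B$ and transverse to $\partial B$. Consider a normal surface with a finite map to a neighborhood of $B$ which is an $m$--sheeted covering over the complement of $D$. We call the preimage of $B$ an \emph{$(m,d)$--cover}.

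\begin{theorem}\label{thm:cover}
For every link $Y$ there are integers $m$ and $d$, computable from the resolution graph, with the following property. For every one-parameter deformation of an isolated surface singularity with link $Y$, the normalization of a suitable representative of the nearby fiber is an $(m,d)$--cover.
\end{theorem}

Every Stein domain of complex dimension two is diffeomorphic to a branched cover of the ball \cite{LP}. The content of Theorem~\ref{thm:cover} is that the branch curve is algebraic and that both degrees are controlled by $Y$. The main step is to construct, for every analytic structure, a finite map $(X,0)\to(\CC^2,0)$ whose discriminant has a topological type prescribed by the graph. The closest earlier result of this kind is due to Belotto da Silva, Fantini, N\'emethi and Pichon \cite{BFNP}, who bound the multiplicity and the combinatorics of the polar curves of generic \emph{linear} projections in terms of $Y$. We project by functions of high order instead, which allows us to compute the discriminant completely.

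Turning to general Stein fillings, recall that a filling is \emph{unexpected} \cite{PS} if it is diffeomorphic neither to a Milnor filling nor to the minimal resolution. Many non-rational links have infinitely many unexpected fillings \cite[Theorem~1.4]{BNP}. For rational singularities, unexpected fillings were found in \cite{PS}, but the Betti numbers of all Stein fillings are bounded. Question~1.6 of \cite{BNP} asks whether the link of a rational singularity can have infinitely many Stein fillings, or even infinitely many minimal symplectic fillings. The answer to both parts is yes.

\begin{theorem}\label{thm:rational}
For $j\geq2$, let $\Gamma_j$ be the star-shaped graph of rational curves with a central vertex of weight $-8$ and eight legs, each a chain of $2j-1$ vertices of weight $-2$. Then $\Gamma_j$ is the graph of a rational singularity with reduced fundamental cycle, and its contact link has infinitely many Stein fillings with pairwise non-isomorphic fundamental groups. All but finitely many of them are unexpected.
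\end{theorem}

These links are L-spaces \cite{NemL} and are supported by planar open books. The first planar contact manifolds with infinitely many Stein fillings were found recently by Baykur \cite{Bay}, and Ozbagci \cite{Oz} modified them to obtain rational homology spheres. Those papers do not treat canonical contact structures on links. Like them, we conjugate part of a monodromy factorization and distinguish the fillings by fundamental groups. The twisted fiber sums that we use go back to Ozbagci and Stipsicz \cite{OS}; our new input is a planar relation whose vanishing cycles fail to span the homology of a double cover.

\smallskip
\noindent\textit{Organization of the paper:} Section~\ref{s:cover} constructs the projections and proves Theorem~\ref{thm:cover}. In Section~\ref{s:finite} we show that there are finitely many $(m,d)$--covers up to deformation, and deduce Theorems~\ref{thm:main} and~\ref{thm:P}. Section~\ref{s:rational} contains the proof of Theorem~\ref{thm:rational}.

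\section{Proof of Theorem~\ref{thm:cover}}\label{s:cover}

Throughout this section, $\lambda\colon(\XX,0)\to(\CC,0)$ is a deformation of an isolated surface singularity $(X,0)$. The minimal resolution of a surface means the minimal resolution of its normalization.

\subsection{Representatives of the nearby fiber}\label{ss:rep}
The function $|x|^2+|y|^2$ on a branched cover of $B$ is only weakly plurisubharmonic, so we first explain how it determines a Stein deformation class. Let $W=\{\psi\leq c\}$ be a compact domain in a smooth complex surface, where $\psi$ is smooth and plurisubharmonic and $c$ is a regular value. Suppose that there is a strictly plurisubharmonic function $\theta$ near $W$. For small $\eta>0$, the set $\{\psi+\eta\theta\leq c\}$, taken in a small neighborhood of $W$, is a Stein domain diffeomorphic to $W$. Its deformation class is independent of $\eta$ and $\theta$, because the possible functions $\theta$ form a convex set. We call it the Stein deformation class of $(W,\psi)$. It is the usual class when $\psi$ is strictly plurisubharmonic. It is also locally constant in smooth families of such domains, since $\theta$ remains strictly plurisubharmonic on a compact set under a small change of the complex structure.

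A \emph{distance function} on $\XX$ is a finite sum $\psi=\sum|h_i|^2$, with $h_i\in\OO_{\XX,0}$, whose zero set on $X$ is $\{0\}$. We call $X_t\cap\{\psi\leq\epsilon\}$, for $0<|t|\ll\epsilon\ll1$, a \emph{representative} of the nearby fiber. The following fact is standard.

\begin{lemma}\label{lem:rep}
The diffeomorphism type of the minimal resolution of the nearby fiber does not depend on the distance function. For a smoothing, neither does the Stein deformation class.
\end{lemma}

\begin{proof}
Given distance functions $\psi_0,\psi_1$, put $\psi_s=(1-s)\psi_0+s\psi_1$ for $s\in[0,1]$. There is a punctured neighborhood of $0$ in $X$ on which no $\psi_s$ has a critical point. Otherwise, the curve selection lemma gives a real analytic arc $(p(\tau),s(\tau))$ with $p(0)=0$, such that $p(\tau)\in X\setminus\{0\}$ is critical for $\psi_{s(\tau)}$ when $\tau>0$. This is impossible, as both $\psi_0(p(\tau))$ and $\psi_1(p(\tau))$ have positive derivative for small $\tau>0$.

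The map $\lambda$ is a submersion along $X\setminus\{0\}$. By compactness, for $0<|t|\ll\epsilon\ll1$ the sets $X_t\cap\{\psi_s=\epsilon\}$, $s\in[0,1]$, are regular levels in the smooth part of $X_t$. Thus the domains that they bound in the minimal resolution form a smooth family, and each $\psi_s$ is plurisubharmonic.
\end{proof}

We may also assume that $\XX$ is normal. Indeed, $\XX$ has depth at least $2$ at the origin, since $X$ is reduced. So every associated component of $\XX$ has dimension at least $2$, and therefore meets $X\setminus\{0\}$. As $\XX$ is smooth along this connected set, $\XX$ is reduced and irreducible. Its normalization is an isomorphism along $X\setminus\{0\}$ and at every smooth point of a fiber. The new central fiber is a Cartier divisor in a normal space, so it has no embedded points. It is again an isolated surface singularity, with the same normalization as $X$. Distance functions pull back to distance functions, and the normalized nearby fibers do not change.

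\subsection{Bounding the non-normality}
Let $X^\nu$ be the normalization of $X$, and put $\delta(X)=\dim_\CC\OO_{X^\nu,0}/\OO_{X,0}$. The next lemma is needed only when $X$ is not normal. It is close in spirit to Elkik's semicontinuity of the geometric genus \cite{Elk}.

\begin{lemma}\label{lem:delta}
If $\XX$ is normal, then $\delta(X)\leq p_g(X^\nu)$.
\end{lemma}

\begin{proof}
Let $R=\OO_{\XX,0}$, with maximal ideal $\mm$. Let $U$ and $U_0$ be the punctured spectra of $R$ and $R/\lambda R$. Then $U_0$ is regular, $H^0(U,\OO)=R$ and $H^0(U_0,\OO)=\OO_{X^\nu,0}$. Put $N=H^1(U,\OO)=H^2_\mm(R)$. Multiplication by $\lambda$ gives an exact sequence
\[
0\longrightarrow\OO_{X^\nu,0}/\OO_{X,0}\longrightarrow N\stackrel{\lambda}{\longrightarrow}N\longrightarrow H^1(U_0,\OO).
\]
The local rings of $U$ are normal of dimension at most $2$, hence Cohen--Macaulay. By local duality, $N$ has finite length. So the kernel and the cokernel of $\lambda$ on $N$ have the same dimension, and $\delta(X)$ is the dimension of the image of $N$ in $H^1(U_0,\OO)$.

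Choose a resolution $\rho\colon V\to\Spec R$ which is an isomorphism over the regular locus, and for which the closure $V_0$ of $U_0$ is regular. Let $F=\rho^{-1}(\mm)$. The dual form of Grauert--Riemenschneider vanishing states that $H^i_F(V,\OO_V)=0$ for $i<\dim V=3$; see \cite{HO}, and \cite{Mur} for general schemes of characteristic zero. Hence $H^1(V,\OO)\to H^1(V\setminus F,\OO)$ is onto. The pullback to $V\setminus F$ of any class in $N$ therefore extends to $V$, and so its restriction to $U_0$ extends to $V_0$. Since $V_0$ is a resolution of $\Spec\OO_{X^\nu,0}$, we get $\delta(X)\leq h^1(V_0,\OO)=p_g(X^\nu)$.
\end{proof}

There is an integer $M$, computable from the resolution graph, such that $p_g\leq M$ for all normal singularities with link $Y$; see \cite[Section~6.8.B]{Nem} or \cite[Proposition~2.4 and Section~3.1]{BNP}. Let $\mathfrak c\subset\OO_{X,0}$ be the annihilator of $\OO_{X^\nu,0}/\OO_{X,0}$. It is also an ideal of $\OO_{X^\nu,0}$. The algebra $\OO_{X,0}/\mathfrak c$ acts faithfully on a vector space of dimension $\delta(X)$, so $\mathfrak c$ has colength at most $\delta(X)^2+\delta(X)$ in $\OO_{X^\nu,0}$. Consequently, when $\XX$ is normal,
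\begin{equation}\label{eq:conductor}
\mm_{X^\nu}^{\,k}\subset\mathfrak c\subset\OO_{X,0}\qquad\text{for all }k\geq M^2+M.
\end{equation}

\subsection{A projection with prescribed discriminant}
By Neumann's theorem \cite{Neu}, the oriented manifold $Y$ determines the graph $\Gamma$ of the minimal good resolution. If $Y=S^3$, we take instead the graph of a single blow-up. The exceptional divisor $E=\sum E_v$ has normal crossings and smooth components. Write $g_v$ for the genus of $E_v$, $\kappa_v$ for the number of nodes of $E$ on $E_v$, and $K$ for the canonical class. By adjunction, $K\cdot E_v=2g_v-2-E_v^2\geq-1$.

Since the intersection form is negative definite, we can fix an integral cycle $Z$, depending only on $\Gamma$, such that
\begin{equation}\label{eq:Z}
-Z\cdot E_v\geq K\cdot E_v+4\qquad\text{for all }v.
\end{equation}
All coefficients of $Z$ are positive. Given $k\geq3$, put $A=kZ=\sum a_vE_v$ and
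\begin{equation}\label{eq:mn}
m=-A^2,\qquad n=\sum_va_v\,(2g_v-2+\kappa_v-2A\cdot E_v).
\end{equation}

\begin{prop}\label{prop:projection}
Let $(X^\nu,0)$ be any normal surface singularity with resolution graph $\Gamma$. There are $f,g\in\mm_{X^\nu}^{\,k}$ such that $\pi=(f,g)\colon(X^\nu,0)\to(\CC^2,0)$ is finite of degree $m$, and its discriminant divisor $D_0$ is reduced with Milnor number $\mu(D_0)<n^2$.
\end{prop}

\begin{proof}
Let $\widetilde X$ be the resolution of a small Stein representative, and let $L=\OO_{\widetilde X}(-Z)$.

\smallskip
\noindent\emph{Step 1: a map to projective space.}
We use the Grauert--Riemenschneider vanishing theorem in the following form \cite[Section~6.4]{Nem}: on any resolution, a line bundle has no $H^1$ if its degree on each exceptional curve is at least that of the canonical bundle.

Let $b$ be the blow-up of a point $p\in E$, or of two distinct points $p,q\in E$, with exceptional curves $F_p,F_q$. By \eqref{eq:Z}, the classes
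\[
b^*(L-K)-3F_p\qquad\text{and}\qquad b^*(L-K)-2F_p-2F_q
\]
have non-negative degree on all exceptional curves of the respective resolutions. Hence $b^*L-2F_p$ and $b^*L-F_p-F_q$ have no $H^1$. It follows that $H^0(L)$ surjects onto $L/\mm_p^2L$ and onto $L/\mm_p\mm_qL$. These restriction maps factor through the finite-dimensional space $H^0(L|_{2E})$. So there are finitely many sections $z_0,\dots,z_N$ of $L$ which define, near $E$, a map to $\PP^N$ that is injective on $E$ and is an immersion at every point of $E$. As functions, the $z_i$ belong to $\mm_{X^\nu}$.

\smallskip
\noindent\emph{Step 2: a general pencil.}
Regard a form $H$ of degree $k$ in $z_0,\dots,z_N$ as a section of $\OO(-A)$. Call $p\in E$ \emph{special} for $H$ if $p$ is a node of $E$ and $H(p)=0$, or if $p$ is a smooth point of $E$ at which $H|_E$ vanishes to order at least $2$. Consider the following conditions on $H$:
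\begin{enumerate}[label=(\alph*)]
\item some $H|_{E_v}$ vanishes to order at least $3$ at a point;
\item $H$ vanishes to order at least $2$ on $\widetilde X$ at a point of $E$;
\item some $H|_{E_v}$ vanishes to order at least $2$ at a node of $E$;
\item $H$ has two distinct special points.
\end{enumerate}
In each case $H$ vanishes on a subscheme of some length $\ell\leq4$, which moves in a family of dimension $\ell-2$. By Step~1 these subschemes embed in $\PP^N$. As $k\geq3$, each of them imposes $\ell$ independent conditions on forms of degree $k$. Thus the forms satisfying one of (a)--(d) lie in a subset of codimension at least $2$ in the projective space of forms. A general pencil $\langle H_1,H_2\rangle$ misses this subset and has no base point on $E$.

Let $f=H_1(z)$ and $g=H_2(z)$, now regarded as functions. They lie in $\mm_{X^\nu}^{\,k}$. Their divisors on $\widetilde X$ are $A+C_f$ and $A+C_g$, where the strict transforms $C_f$ and $C_g$ are disjoint near $E$. Hence $\pi=(f,g)$ is finite, of degree $A\cdot C_g=-A^2=m$.

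The map $\varphi=[f:g]$ to $\PP^1$ is holomorphic near $E$, and it has degree $-A\cdot E_v$ on $E_v$. Let $\Sigma\subset E$ consist of the nodes of $E$ and the ramification points of the maps $\varphi|_{E_v}$. Since (a) and (c) are excluded, these ramification points are simple and are not nodes. There are $2g_v-2-2A\cdot E_v$ of them on $E_v$. Since (d) is excluded, $\varphi$ is injective on $\Sigma$.

\smallskip
\noindent\emph{Step 3: the discriminant.}
Fix $p\in E$. After a linear change of $(f,g)$, we may assume that $H_1(p)\neq0$ and $H_2(p)=0$. We then view $\varphi=g/f$ as a function vanishing at $p$, and $df\wedge dg=f\,df\wedge d\varphi$.

Suppose that $p\in E_v$ is a smooth point of $E$. In suitable coordinates $(u,w)$ we have $f=u^a$ with $a=a_v$, and
\[
df\wedge dg=a\,u^{2a-1}\,\varphi_w\,du\wedge dw.
\]
If $p\notin\Sigma$, then $\varphi_w(p)\neq0$, so $\pi$ is unramified off $E$ near $p$. If $p\in\Sigma$, then $\varphi_w(p)=0$ and $\varphi_{ww}(p)\neq0$. Also $\varphi_u(p)\neq0$, because (b) is excluded. The ramification divisor off $E$ is then the smooth reduced curve $R_p=\{\varphi_w=0\}$, with parameter $u$. On $R_p$, the function $f$ has order $e_p:=a$ and $\varphi$ has order $1$.

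Suppose next that $p\in E_v\cap E_{v'}$ is a node. In suitable coordinates $f=u^aw^{a'}$, where $a=a_v$ and $a'=a_{v'}$. Write $\varphi=\alpha u+\beta w+\cdots$. Since (c) is excluded, $\alpha\beta\neq0$. We have
\[
df\wedge dg=u^{2a-1}w^{2a'-1}\,(a\,w\,\varphi_w-a'u\,\varphi_u)\,du\wedge dw.
\]
The factor in parentheses has linear part $a\beta w-a'\alpha u$. It defines a smooth reduced curve $R_p$, transverse to both axes. On $R_p$, the function $f$ has order $e_p:=a+a'$, and $\varphi=\alpha(1+a'/a)u+\cdots$ again has order $1$.

In both cases, $f$ and $g=f\varphi$ have the coprime orders $e_p$ and $e_p+1$ on $R_p$. So $\pi$ maps $R_p$ bimeromorphically onto a branch of multiplicity $e_p$ with delta invariant $e_p(e_p-1)/2$. In the original coordinates, the tangent direction of this branch is $\varphi(p)$, and these directions are pairwise distinct. Therefore $D_0=\sum_{p\in\Sigma}\pi_*R_p$ is reduced, and two of its branches have intersection number $e_pe_q$. By Step~2 and \eqref{eq:mn}, $\sum e_p=n$. The delta invariant of $D_0$ is thus $n(n-1)/2$, and
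\[
\mu(D_0)=n(n-1)-|\Sigma|+1<n^2.\qedhere
\]
\end{proof}

\begin{example}
Suppose that $E$ is a single curve of genus $g$ with $E^2=-b$, and write $A=aE$. The projection has degree $a^2b$. For every analytic structure, its discriminant consists of $2g-2+2ab$ branches with distinct tangents, each of the topological type of $y^a=x^{a+1}$.
\end{example}

\subsection{Extending the projection to the deformation}
We need two classical facts about a reduced plane curve germ $\{P_0=0\}$ with Milnor number $\mu$; see \cite[Sections~I.2 and~II.1]{GLS}. First, $P_0$ is $(\mu+1)$--determined. In suitable coordinates it is therefore a polynomial $Q_0$ of degree at most $\mu+1$. Second, if the monomials $q_i$ form a basis of the Tjurina algebra of $Q_0$, then $Q_0+\sum c_iq_i$ is a versal deformation. These monomials have degree at most $\mu$. Thus, for any germ $P(x,y,t)$ with $P(x,y,0)=P_0$, there is a biholomorphic germ $\Phi$ of $(\CC^3,0)$ preserving $t$ such that
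\begin{equation}\label{eq:versal}
P=(\text{unit})\cdot Q\circ\Phi,\qquad Q(x,y,t)=Q_0(x,y)+\sum c_i(t)\,q_i(x,y),\quad c_i(0)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $k=\max(3,M^2+M)$, define $m$ and $n$ by \eqref{eq:mn}, and put $d=n^2$. These numbers depend only on $Y$.

We may assume that $\XX$ is normal. Choose $f,g$ on $X^\nu$ by Proposition~\ref{prop:projection}. By \eqref{eq:conductor} they lie in $\OO_{X,0}$, so they extend to $\XX$. We obtain a finite germ
\[
\Pi=(f,g,\lambda)\colon(\XX,0)\to(\CC^3,0).
\]
As $\XX$ is normal, $\Pi_*\OO_\XX$ is a reflexive sheaf on a smooth threefold. Hence it is locally free on a punctured neighborhood of the origin. There, the determinant of the trace form defines the discriminant divisor, off which $\Pi$ is unramified. By the Remmert--Stein theorem this divisor extends across the origin, say as $\{P(x,y,t)=0\}$. The rank and the discriminant of a locally free algebra commute with base change, and $X$ agrees with $X^\nu$ off the origin. So $\Pi$ has degree $m$, and $P(x,y,0)$ is an equation of the reduced curve $D_0$.

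Apply \eqref{eq:versal} and replace $\Pi$ by $\Phi\circ\Pi$. Each $X_t$ is now a finite cover of degree $m$ of a fixed neighborhood of $0\in\CC^2$. It is unramified off the algebraic curve $D_t=\{Q(\cdot,\cdot,t)=0\}$, whose degree is at most $\mu(D_0)+1\leq d$. We give $D_t$ its reduced structure. For small $\epsilon$, the curve $D_0$ is smooth along the sphere $|x|^2+|y|^2=\epsilon$ and transverse to it. The same holds for $D_t$ when $|t|\ll\epsilon$. Finally, $\Pi^*(|x|^2+|y|^2)$ is a distance function on $\XX$. After rescaling $\CC^2$, the normalization of the representative that it defines is an $(m,d)$--cover.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:P}}\label{s:finite}

\subsection{Finiteness of branched covers}
Let $\psi$ be the pullback of $|x|^2+|y|^2$ to an $(m,d)$--cover. Near a point over $D\cap\partial B$, the covering map has the form $(u,w)\mapsto(u,w^e)$, where $D$ is the first coordinate axis. By transversality, the cover is smooth along its boundary and $1$ is a regular value of $\psi$. A surface that is finite over a ball is Stein. So a smooth $(m,d)$--cover has a Stein deformation class, as in Subsection~\ref{ss:rep}.

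\begin{prop}\label{prop:finite}
For fixed $m$ and $d$, the minimal resolutions of $(m,d)$--covers have finitely many oriented diffeomorphism types. The smooth $(m,d)$--covers fall into finitely many Stein deformation classes.
\end{prop}

\begin{proof}
\emph{Step 1: a parameter space.}
The reduced plane curves of degree at most $d$ are parametrized by a finite union of quasiprojective varieties. The generic curve of each variety has an embedded resolution over a finite extension of its function field. Spreading out and using Noetherian induction, we find finitely many smooth varieties $T$, with algebraic families $\DD\subset\CC^2\times T$, such that:
\begin{enumerate}[label=(\roman*)]
\item every reduced curve of degree at most $d$ is a fiber $D_s$ of one of the families;
\item there is a composition $\sigma$ of blow-ups of $\CC^2\times T$ along sections over $T$, lying over singular points of the curves $D_s$, for which $\sigma^{-1}(\DD)$ is a relative normal crossing divisor.
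\end{enumerate}
Condition (ii) means that $\sigma^{-1}(\DD)$ is locally $\{u=0\}$ or $\{uw=0\}$ in coordinates $(u,w,s)$, where $s$ denotes coordinates on $T$.

Let $T^\circ\subset T$ be the set of $s$ for which $D_s$ is smooth along $\partial B$ and transverse to it. This set is open and semialgebraic, so it has finitely many connected components. For $s\in T^\circ$, the group $\pi_1(B\setminus D_s)$ is finitely generated, so $B\setminus D_s$ has finitely many $m$--sheeted coverings. By the Grauert--Remmert theorem \cite{GR}, a finite covering of the complement of a divisor in a complex manifold extends uniquely to a normal finite branched cover. Thus each $s$ contributes a finite set of diffeomorphism types and a finite set of Stein deformation classes. It suffices to show that these sets are locally constant on $T^\circ$.

\smallskip
\noindent\emph{Step 2: simultaneous resolution of the covers.}
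Fix $s_0\in T^\circ$. Choose a small ball $U\subset T^\circ$ about $s_0$, and an open ball $B'\supset B$ so close to $B$ that all $D_s$, $s\in U$, are smooth along and transverse to the spheres from $\partial B$ to $\partial B'$. We can lift vector fields from $U$ to $\sigma^{-1}(\overline{B'}\times U)$ so that they are tangent to the boundary and to $\sigma^{-1}(\DD)$. Hence this pair is a trivial smooth fibration over $U$. It follows that, for every $s\in U$, restriction is a bijection from the coverings of $(B'\times U)\setminus\DD$ to those of $B\setminus D_s$.

Fix an $m$--sheeted covering, and extend it to a normal finite cover $\mathcal N$ of $\sigma^{-1}(B'\times U)$. Over a polydisc with coordinates $(u,w,s)$ as above, the covering is pulled back from the $(u,w)$ factor. By uniqueness of the extension, $\mathcal N$ is there the product of the parameter space with a normal cover of the bidisc branched along the axes. Such a cover is smooth except for cyclic quotient singularities over the origin \cite[Section~III.5]{BHPV}. After shrinking $U$, we resolve these singularities in the product neighborhoods.

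We obtain a holomorphic submersion $\mathcal R\to U$, with a proper map to $B'\times U$, whose fibers are resolutions of the normal covers of $B'$. The compact curves in the fibers sweep out a divisor that is proper over $U$ and is locally a product with $U$. As $U$ is simply connected, its irreducible components $\EE_i$ have irreducible reduced fibers $E_{i,s}$.

\smallskip
\noindent\emph{Step 3: passing to minimal resolutions.}
The numbers $E_{i,s}^2$ and $K\cdot E_{i,s}$ are independent of $s$. So if one $E_{i,s}$ is a smooth rational $(-1)$--curve, then all are, and $\EE_i\to U$ is a $\PP^1$--bundle whose normal bundle has degree $-1$ on the fibers. By the Fujiki--Nakano theorem \cite{FN}, such a divisor can be blown down along its fibers to a submanifold of a complex manifold. This contracts $E_{i,s}$ in each fiber. The new family is again a submersion over $U$ with a proper map to $B'\times U$, and the remaining divisors still have irreducible reduced fibers. After finitely many steps we reach a family $\mathcal R'\to U$ whose fibers are the minimal resolutions.

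The value $1$ is regular for $\psi$ on every fiber. By Ehresmann's theorem, $\{\psi\leq1\}\subset\mathcal R'$ is a smooth fiber bundle over $U$, so the diffeomorphism type of the fiber is constant. A cover is smooth exactly when no $\EE_i$ remains, and this condition does not depend on $s$. In that case we have a smooth family of domains as in Subsection~\ref{ss:rep}, and the Stein deformation class is constant as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Milnor fiber is smooth, so it equals its normalization. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:rep}, it is Stein deformation equivalent to a smooth $(m,d)$--cover, where $m$ and $d$ depend only on $Y$. Now apply Proposition~\ref{prop:finite}.
\end{proof}

The same three results give the following statement for arbitrary deformations.

\begin{prop}\label{prop:nearby}
The minimal resolutions of the nearby fibers of all one-parameter deformations of all isolated surface singularities with link $Y$ have finitely many oriented diffeomorphism types.\qed
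\end{prop}

\subsection{Smoothings of modifications}\label{ss:modifications}
Let $(X,0)$ be normal. A \emph{modification} is a proper map $\rho\colon X'\to X$ which is an isomorphism over $X\setminus\{0\}$, where $X'$ is reduced of pure dimension $2$. Put $E'=\rho^{-1}(0)$, a connected compact set. A \emph{smoothing} of $X'$ is a germ along $E'$ of a flat map $\XX'\to\CC$ whose central fiber is $X'$ and whose other fibers $X'_t$ are smooth. The associated filling of $Y$ is
\[
W'=X'_t\cap\{\psi\leq\epsilon\},\qquad0<|t|\ll\epsilon\ll1,
\]
where $\psi$ is a smooth extension of the pullback to $X'$ of a distance function on $X$. By the proof of Lemma~\ref{lem:rep}, its diffeomorphism type does not depend on $\psi$. For a $\QQ$-Gorenstein smoothing of a P-resolution, or more generally of a P-modification \cite{Kol}, the class $K_{\XX'}$ is $\QQ$-Cartier and positive on every curve in $E'$. This is the only property of P-resolutions that we use.

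\begin{proof}[Proof of Theorem~\ref{thm:P}]
The space $\XX'$ is normal by Serre's criterion, since $X'$ is reduced and the other fibers are smooth. By a theorem of Riemenschneider \cite{Rie}, a holomorphic map with strongly pseudoconvex central fiber is $1$--convex after shrinking around the exceptional set. It then has a relative Remmert reduction \cite{KS}. In our case, this is a proper map $\kappa\colon\XX'\to\XX$ over $\CC$ with $\kappa_*\OO_{\XX'}=\OO_\XX$, which contracts the compact curves in the fibers and is biholomorphic away from them.

The germ of $\XX$ at the point $0=\kappa(E')$ is normal. Its central fiber $X_0$ has no embedded points, and $X_0\setminus\{0\}\cong X\setminus\{0\}$. Thus $X_0$ is an isolated surface singularity with normalization $X$. It need not be normal, but Proposition~\ref{prop:nearby} applies to it. Define $W'$ using a distance function pulled back from $\XX$. Then $W'$ is a resolution of the nearby fiber of $\XX$, so it is an iterated blow-up of the minimal resolution. This proves the first assertion.

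If $K_{\XX'}$ is $\QQ$-Cartier and positive on the curves in $E'=\kappa^{-1}(0)$, then it is $\kappa$--ample over a neighborhood of $0$. Hence $W'$ contains no smooth rational $(-1)$--curve, and it is itself the minimal resolution. This proves the second assertion.
\end{proof}

\section{Unexpected fillings for rational singularities}\label{s:rational}

Let $P=\Sigma_0^8$ be the sphere with eight holes. Write $t_c$ for the positive Dehn twist about $c$, and let $\Delta=t_{\delta_1}\cdots t_{\delta_8}$ be the boundary multitwist, a central element of $\M(P)$.

The graph $\Gamma_j$ is a tree of rational curves in which every vertex satisfies $\kappa_v\leq-E_v^2$, with strict inequality at the eight ends. So it is negative definite, and it is the graph of a rational singularity with reduced fundamental cycle. For such a graph, the canonical contact structure is supported by the Gay--Mark open book \cite{GM,PaSt}. Its page is the connected sum, along the edges, of spheres with $-E_v^2-\kappa_v$ holes. Its monodromy has one positive twist for each neck and one for each hole. For $\Gamma_j$, each leg contributes one hole and $2j-1$ necks parallel to it. The open book is therefore $(P,\Delta^{2j})$.

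A factorization of $\Delta^{2j}$ into positive twists about homologically essential curves defines an allowable Lefschetz fibration, and hence a Stein filling of the link \cite{LP,AO}. We will construct infinitely many such factorizations.

\subsection{A relation on the eight-holed sphere}
Call a simple closed curve in $P$ \emph{even} if it splits the holes into two non-empty sets of even size. Even curves are homologically essential. Cap off $P$ to a sphere $F$, and let $\widetilde F\to F$ be the double cover branched at the centers of the eight caps. Then $\widetilde F$ has genus $3$, and the covering involution acts by $-1$ on $H=H_1(\widetilde F;\Z)\cong\Z^6$. An even curve $c$ has two lifts, with classes $\pm v(c)\in H$.

\begin{lemma}\label{lem:relation}
There are even curves $c_1,\dots,c_8$ such that
\[
t_{c_1}\cdots t_{c_8}=\Delta^2\quad\text{in }\M(P),
\]
and such that the subgroup $\Lambda\subset H$ generated by the $v(c_i)$ satisfies $0<\rk\Lambda<6$.
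\end{lemma}

\begin{proof}
Let $C\subset\PP^1\times\PP^1$ be a general curve of bidegree $(2,2)$, and denote the two projections by $x$ and $h$. The curve $C$ is elliptic, and each projection restricts to a double cover $C\to\PP^1$ with four branch points. Let $S_0$ be the double cover of $\PP^1\times\PP^1$ branched along $C$. On $S_0$, both $x$ and $h$ are conic bundles with four singular fibers. Each singular fiber consists of two $(-1)$--spheres meeting transversely at one point, and these spheres are sections of the other conic bundle.

Let $h_1,\dots,h_4$ be the branch points of $h|_C$, and let $q_i\in S_0$ be the node of $h^{-1}(h_i)$. It lies over a ramification point of $h|_C$. There $x|_C$ is unramified, because $C$ is smooth. So $q_i$ lies in a smooth fiber of $x$. For general $C$ these four fibers are distinct. (For instance, define $h$ and $x$ by the linear systems $|2o|$ and $|o+o'|$, where $o$ is the origin of $C$ and $o'$ is not $2$--torsion.)

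Let $S$ be the blow-up of $S_0$ at $q_1,\dots,q_4$, with exceptional spheres $e_i$. Then
\begin{equation}\label{eq:fiber}
h^*(h_i)=\sigma_i+\sigma_i'+2e_i,
\end{equation}
and the eight curves $\sigma_i,\sigma_i'$ are disjoint sections of $x\colon S\to\PP^1$ of self-intersection $-2$. The map $x$ is a genus zero Lefschetz fibration with eight singular fibers. Remove tubular neighborhoods of the sections, and identify a regular fiber with $F\supset P$. The monodromy gives a relation $t_{c_1}\cdots t_{c_8}=\Delta^2$, where the exponent records the self-intersection of the sections.

In each of the four original singular fibers of $x$, both components map isomorphically to $\PP^1$ under $h$, so each meets four sections. In each of the four new singular fibers, $e_i$ meets two sections and the other component meets six. Thus all the $c_i$ are even. A curve enclosing two holes has non-separating lifts in $\widetilde F$, so $\Lambda\neq0$.

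Let $S^\circ\subset S$ be the complement of the sections. Pull back the double cover $h|_C\colon C\to\PP^1$ along $h\colon S^\circ\to\PP^1$, and normalize. By \eqref{eq:fiber}, the result is an \emph{unramified} double cover $\widetilde S^\circ\to S^\circ$, and it comes with a map to $C$. Over the regular fiber, this cover is $\widetilde F$ with its ramification points removed, and the map to $C$ extends to a non-constant holomorphic map $\widetilde F\to C$. Each $c_i$ bounds a Lefschetz thimble in $S^\circ$, which lifts to $\widetilde S^\circ$. Hence the lifts of $c_i$ become null-homotopic in $C$. So $\Lambda$ lies in the kernel of the surjection $H_1(\widetilde F;\QQ)\to H_1(C;\QQ)$, and $\rk\Lambda\leq4$.
\end{proof}

\begin{lemma}\label{lem:gamma}
There is an even curve $\gamma$ whose class $v=v(\gamma)$ satisfies $v\notin\Lambda_\QQ$ and $\Lambda\cdot v\neq0$, where $\Lambda_\QQ=\Lambda\otimes\QQ$.
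\end{lemma}

\begin{proof}
Arrange the holes in a row. For $i=1,\dots,6$, let $\gamma_i$ be the standard curve enclosing holes $i$ and $i+1$. The classes $v_i=v(\gamma_i)$ form a basis of $H\otimes\QQ$, with $v_i\cdot v_{i+1}=\pm1$. They do not all lie in $\Lambda_\QQ$. If some of them do, choose two consecutive ones of which exactly one lies in $\Lambda_\QQ$, and let $v$ be the other. If none of them does, let $v$ be any $v_i$ that pairs non-trivially with $\Lambda$. One exists because $\Lambda\neq0$ and the intersection form is non-degenerate.
\end{proof}

\subsection{Twisted fiber sums}
Fix $j\geq2$. For an odd prime $p$, put $c_i'=t_\gamma^{\,p}(c_i)$. Since $\Delta$ is central, Lemma~\ref{lem:relation} gives
\begin{equation}\label{eq:factorization}
\Delta^{2j}=(t_{c_1}\cdots t_{c_8})^{j-1}\;t_{c_1'}\cdots t_{c_8'}.
\end{equation}
Let $W_p$ be the corresponding Stein filling of the link of $\Gamma_j$. All these fillings have Euler characteristic $8j-6$.

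\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $\Lambda_p\subset H$ be generated by the classes of the lifts of all the curves in \eqref{eq:factorization}. The twist $t_\gamma$ lifts to the product of the twists about the two lifts of $\gamma$. So the lift of $t_\gamma^{\,p}$ acts on $H$ by $y\mapsto y\pm2p\,(y\cdot v)\,v$, with a sign fixed by convention. Write $\Lambda\cdot v=e\Z$ with $e>0$. Then
\[
\Lambda_p=\Lambda+2pe\,\Z v.
\]
Since $\Z v\cap\Lambda=0$, the class of $v$ has order exactly $2pe$ in $H/\Lambda_p$.

Up to homotopy, $W_p$ is obtained from $P$ by attaching $2$--cells along the curves in \eqref{eq:factorization}. These curves are even. So the connected double cover $\widetilde P\subset\widetilde F$ of $P$ extends to a double cover $\widetilde W_p\to W_p$. The group $H_1(\widetilde W_p)$ is the quotient of $H_1(\widetilde P)$ by the lifts of the curves.

With coefficients in $\Z[\frac12]$, these groups split into invariant and anti-invariant parts under the covering involution. The map $H_1(\widetilde P)\to H$ is onto, and its kernel is generated by the boundary circles, which are invariant. Hence the anti-invariant part of $H_1(\widetilde P;\Z[\frac12])$ maps isomorphically onto $H\otimes\Z[\frac12]$. It follows that the anti-invariant summand of $H_1(\widetilde W_p;\Z[\frac12])$ is $(H/\Lambda_p)\otimes\Z[\frac12]$. In particular, $H_1(\widetilde W_p;\Z)$ contains an element of order $p$.

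A finitely generated group has finitely many subgroups of index two, and each of them has a finitely generated abelianization. So a given group is isomorphic to $\pi_1(W_p)$ for only finitely many primes $p$. Thus infinitely many of the $W_p$ have pairwise non-isomorphic fundamental groups. By Theorem~\ref{thm:main}, all but finitely many of them are unexpected.
\end{proof}

By Theorem~\ref{thm:P}, all but finitely many of the $W_p$ also fail to be homotopy equivalent to any filling obtained by smoothing a modification, since blowing up does not change the fundamental group.

\begin{thebibliography}{99}

\bibitem{AO} S.~Akbulut and B.~Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Bay} R.~\.I.~Baykur, \emph{Planar contact $3$--manifolds with infinitely many Stein fillings}, arXiv:2607.21303.

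\bibitem{BNP} R.~\.I.~Baykur, A.~N\'emethi and O.~Plamenevskaya, \emph{Stein fillings vs. Milnor fibers}, arXiv:2403.12216.

\bibitem{BFNP} A.~Belotto da Silva, L.~Fantini, A.~N\'emethi and A.~Pichon, \emph{Polar exploration of complex surface germs}, arXiv:2103.15444.

\bibitem{CNPP} C.~Caubel, A.~N\'emethi and P.~Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact $3$-manifolds}, Topology 45 (2006).

\bibitem{Elk} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).

\bibitem{FN} A.~Fujiki and S.~Nakano, \emph{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. 7 (1971/72).

\bibitem{GM} D.~Gay and T.~Mark, \emph{Convex plumbings and Lefschetz fibrations}, J. Symplectic Geom. 11 (2013).

\bibitem{GR} H.~Grauert and R.~Remmert, \emph{Komplexe R\"aume}, Math. Ann. 136 (1958).

\bibitem{GLS} G.-M.~Greuel, C.~Lossen and E.~Shustin, \emph{Introduction to singularities and deformations}, Springer, 2007.

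\bibitem{HO} R.~Hartshorne and A.~Ogus, \emph{On the factoriality of local rings of small embedding codimension}, Comm. Algebra 1 (1974).

\bibitem{KS} K.~Knorr and M.~Schneider, \emph{Relativexzeptionelle analytische Mengen}, Math. Ann. 193 (1971).

\bibitem{Kol} J.~Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry 1 (1991).

\bibitem{LP} A.~Loi and R.~Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001).

\bibitem{Mori} A.~Mori, \emph{Liftable braid factorizations from line arrangements: Hironaka's relations and a Zariski pair}, arXiv:2611.10328.

\bibitem{Mur} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, arXiv:2101.10397.

\bibitem{NemL} A.~N\'emethi, \emph{Links of rational singularities, L-spaces and LO fundamental groups}, Invent. Math. 210 (2017).

\bibitem{Nem} A.~N\'emethi, \emph{Normal surface singularities}, Springer, 2022.

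\bibitem{Neu} W.~Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. 268 (1981).

\bibitem{Oz} B.~Ozbagci, \emph{Contact $3$--manifolds with infinitely many rational homology ball Stein fillings}, arXiv:2610.34381.

\bibitem{OS} B.~Ozbagci and A.~Stipsicz, \emph{Contact $3$-manifolds with infinitely many Stein fillings}, Proc. Amer. Math. Soc. 132 (2004).

\bibitem{PaSt} H.~Park and A.~Stipsicz, \emph{Smoothings of singularities and symplectic surgery}, J. Symplectic Geom. 12 (2014).

\bibitem{PS} O.~Plamenevskaya and L.~Starkston, \emph{Unexpected Stein fillings, rational surface singularities, and plane curve arrangements}, Geom. Topol. 27 (2023).

\bibitem{PP} P.~Popescu-Pampu, \emph{On the smoothings of non-normal isolated surface singularities}, arXiv:1501.04221.

\bibitem{Rie} O.~Riemenschneider, \emph{Familien komplexer R\"aume mit streng pseudokonvexer spezieller Faser}, Comment. Math. Helv. 51 (1976).

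\end{thebibliography}

\end{document}
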